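\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,cite}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{{\mathcal F}}
\def\Q{{\mathcal Q}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\fa{{\mathfrak a}}
\def\fp{{\mathfrak p}}
\def\sfh{{\mathsf h}}
\def\sfs{{\mathsf s}}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Free expansion of a dilute Bose gas]{Free expansion of a dilute Bose gas in the Thomas--Fermi regime}
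\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ Bosons with a repulsive short-range interaction of scattering length $\fa$, hard spheres included, which are released from the ground state of a harmonic trap. We prove that the Gross--Pitaevskii equation describes the expansion in trace norm, uniformly for all times and for all couplings $g=8\pi N\fa\le N^\kappa$, where $\kappa>0$ is an absolute constant. For large $g$, the gas remains completely condensed in the explicit scaling solution of Castin and Dum. The proof rests on a superposition theorem: for times and couplings up to a power of $N$, the $N$-body evolution is an average over approximate solutions of the Gross--Pitaevskii equation, with errors that contain no exponential factor.
\end{abstract}

\maketitle

\section{Introduction}

The first atomic condensates \cite{And,Dav} were detected by switching off the trap and imaging the cloud after it had expanded. Experiments of this kind are usually interpreted with the scaling solution of Castin and Dum \cite{CD} and of Kagan, Surkov and Shlyapnikov \cite{KSS}. It applies in the Thomas--Fermi regime, where the coupling constant of the Gross--Pitaevskii (GP) equation is large. To derive it from the Schr\"odinger equation, one has to handle {\em long times} and {\em large coupling} together.

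For the mean-field scaling, Grillakis, Machedon and Margetis \cite{GMM1,GMM2} took a step in both directions. In \cite{GMM2} they used a pseudoconformal law to obtain a Fock-space error $C(1+t)^{1/2}N^{-1/2}$ for a repulsive potential of any fixed size. Their constant comes from Gronwall's inequality, and is exponential in the size of the potential. Here we let the coupling grow like a power of $N$, in the dilute scaling, and obtain estimates for reduced density matrices which hold for all times.

We first describe the model, then recall what is known, and then state our results.

{\bf The model.}
On $L^2_s(\R^{3N})$ consider
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}v(x_i-x_j)~,\qquad U(x)=\frac14\sum_{k=1}^3\omega_k^2x_k^2~.
\]
The trap frequencies $\omega_k>0$ are fixed. The potential $v:\R^3\to[0,\infty]$ may depend on $N$ in any way. We assume only that
\begin{equation}\label{adm}
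v\ \text{is measurable and radial, and}\ v(x)=0\ \text{for}\ |x|\ge \tfrac12N^{-3/4}~.
\end{equation}
The operator $H_N$ is defined by its quadratic form, and acts in the closure of the form domain. Let $\fa$ be the scattering length of $v$, and set
\[
g=8\pi N\fa~.
\]
For the couplings considered below and large $N$, \eqref{adm} covers hard spheres and all potentials $\fa^{-2}V(x/\fa)$ with a fixed radial $V\ge0$ of finite range and unit scattering length.

For a normalized $\Psi$, let $\gamma^{(k)}(t)$ be the $k$-particle density matrix of $e^{-itH_N}\Psi$, with trace one, and let $\gamma=\gamma^{(1)}$. We write $\Pi(\phi)=|\phi\ra\la\phi|$, and $\|\cdot\|_{\tr}$ for the trace norm. The GP equation is
\begin{equation}\label{GP}
i\partial_t\phi=-\Delta\phi+g|\phi|^2\phi~.
\end{equation}
The functional $\cE_g(\phi)=\int|\nabla\phi|^2+U|\phi|^2+\frac g2|\phi|^4$ has a unique positive minimizer $\phi_g$ on the unit sphere of $L^2$ \cite{LSY}. Let $\phi^{GP}$ be the solution of \eqref{GP} with initial value $\phi_g$.

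Next we define the scaling solution. Let $\rho=(\mu-U)_+$, with $\mu$ chosen so that $\int\rho=1$. Let $R=g^{1/5}$ and
\begin{equation}\label{ode}
\ddot\lambda_k=\frac{\omega_k^2}{\lambda_kD}~,\qquad D=\lambda_1\lambda_2\lambda_3~,\qquad\lambda_k(0)=1~,\quad\dot\lambda_k(0)=0~.
\end{equation}
With $y_k=x_k/(R\lambda_k)$, define the unitary map
\[
(S_t\psi)(x)=(R^3D)^{-1/2}\exp\Big(i\sum_k\frac{\dot\lambda_k}{4\lambda_k}x_k^2-iR^2\mu\int_0^t\frac{ds}{D(s)}\Big)\psi(y)~.
\]
The Castin--Dum wave function is $\phi^{CD}(t)=S_t\sqrt\rho$.

{\bf Earlier results.}
For fixed $g$, condensation in the ground state was proved by Lieb and Seiringer \cite{LS}, and \eqref{GP} was derived by Erd\H os, Schlein and Yau \cite{ESY1,ESY2}. Rates of convergence and a norm approximation followed \cite{P,BOS,BS,COS}. Pickl's estimates are uniform in time when the solution decays, and hard spheres are discussed in his preprint \cite{P08}. For softer interactions, see also the time-independent bounds in \cite{DL,NRS}. In all these works the coupling is fixed.

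When $g$ grows like a power of $N$, static results are available; see, e.g., \cite{LSY,ABS,BBCO}. Much less is known about the dynamics. Dimonte and Giacomelli \cite{DG} treat the soft potentials $gN^{3\beta-1}V(N^\beta x)$ with $\beta<1/6$. Their error is doubly exponential, so that times of order one require $g$ to be at most a power of $\log\log N$. The papers \cite{CSWZ,CSZ} derive the compressible Euler equations on bounded time intervals, with a semiclassical parameter (here $g^{-2/5}$) which tends to zero slowly. Chong, Shen and Zhang \cite{CSZ} state as an open problem the case where this parameter is a negative power of $N$.

{\bf Main results of this paper.}

\begin{theorem}\label{main}
There are absolute constants $\kappa,c>0$, and a constant $C$ depending only on the trap, with the following property. Let $v$ satisfy \eqref{adm}, and let $\Psi$ be a normalized ground state of $H_N+\sum_jU(x_j)$.
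\begin{enumerate}
\item If $1\le g\le N^\kappa$, then
\[
\sup_{t\ge0}\big\|\gamma(t)-\Pi(\phi^{CD}(t))\big\|_{\tr}\le Cg^{-c}~.
\]
\item Uniformly over all $v$ with $0\le g\le N^\kappa$,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\big\|\gamma(t)-\Pi(\phi^{GP}(t))\big\|_{\tr}=0~.
\]
\end{enumerate}
\end{theorem}

Thus, in the Thomas--Fermi regime the gas stays completely condensed during the whole expansion. Both its density and its phase are determined by the three ordinary differential equations \eqref{ode}.

The many-body part of the proof is a general statement. Let $\sfh=-\Delta+|x|^2$, and let $\Sigma$ be the space with norm $\|\sfh^{1/2}\phi\|_2$. We call $\phi\in C([0,T];\Sigma)$ an {\em $\eta$-solution} if
\[
\int_0^T\big\|i\partial_t\phi+\Delta\phi-g|\phi|^2\phi\big\|_\Sigma\,dt\le\eta~.
\]

\begin{theorem}\label{super}
There are absolute constants $p_0,M_0$ with the following property. Let $M\ge M_0$ and $N\ge M^{p_0}$, and let $v$ satisfy \eqref{adm} with $g\le M$. Let $\Psi$ and $\phi_0$ be normalized, with
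\[
\Big\la\Psi,\Big(H_N+\sum_j|x_j|^2\Big)\Psi\Big\ra\le NM~,\quad\|\phi_0\|_\Sigma\le M~,\quad\la\phi_0,\gamma(0)\phi_0\ra\ge1-M^{-p_0}~.
\]
Then there is a probability measure on the $M^{-1}$-solutions $\phi$ on $[0,M]$ with $\phi(0)=\phi_0$, such that
\[
\big\|\gamma^{(k)}(t)-\E\,\Pi(\phi(t))^{\otimes k}\big\|_{\tr}\le M^{-1}\qquad\text{for }0\le t\le M~,\ 1\le k\le M~.
\]
\end{theorem}

Theorem \ref{super} assumes no stability of the GP flow and no correlation structure in $\Psi$. On polynomial scales, it reduces the validity of GP theory to a stability question for the one-particle equation. Here is one consequence.

\begin{corollary}\label{linear}
Assume the hypotheses of Theorem \ref{super}, with a larger absolute constant in place of $p_0$. Let $\phi$ solve \eqref{GP} with $\phi(0)=\phi_0$, and let $T\le M$. Suppose that the propagator of
\[
i\partial_tw=-\Delta w+2g|\phi|^2w+g\phi^2\overline w
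\]
from time $s$ to time $t$ has norm at most $M$ on $H^1$, for $0\le s\le t\le T$. Then $\|\gamma(t)-\Pi(\phi(t))\|_{\tr}\le M^{-1}$ on $[0,T]$.
\end{corollary}

\begin{remark}
The exponent $\kappa$ given by the proof is small, and we do not compute it. The gas is dilute as long as $g\ll N^{5/6}$, so we cover only part of the dilute regime. Also, unlike \cite{GMM2}, we approximate reduced density matrices and not the $N$-body vector in norm.
\end{remark}

The paper is organized as follows. In section \ref{scal} we show that $\phi^{CD}$ is stable under small forcing. We use an energy which plays the role of the pseudoconformal energy of \cite{GMM2}, and Stringari's observation \cite{Str} that the sound modes of $\rho$ are polynomials.

In section \ref{dress} we introduce an annihilation operator dressed with a nearest-neighbor factor of Dyson's type \cite{Dy}. Other dressed operators appear in \cite{BBCO,BK}. Its commutator with the Hamiltonian is computed in the Appendix, in the spirit of the oscillating test functions of homogenization theory \cite{CM}.

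In section \ref{decomp} we decompose a state into condensates by a von Neumann measurement of the field; compare \cite{AK}. In section \ref{paths} we prove Theorem \ref{super}. It is a quantitative counterpart, in the dilute scaling, of the method of Ammari and Nier \cite{AN}, who transport limiting Wigner measures using the superposition principle of \cite{AGS}. Section \ref{ground} treats the initial state, and section \ref{late} completes the proof of Theorem \ref{main}.

Throughout, $C$ and $c$ are positive constants which change from line to line. In exponents they are absolute; as factors they may depend on the trap. We write $\la t\ra=1+|t|$. We fix $\vartheta\in C_0^\infty((-2,2))$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-1,1]$. Inner products are antilinear in the first entry.

\section{Scaling transformation for the GP equation}\label{scal}

This section is devoted to the following stability result. Its notation is not used in sections \ref{dress}--\ref{ground}.

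\begin{proposition}\label{CD}
There is an absolute constant $C_0$ such that the following holds for large $g$ and all $T\ge1$. If $\phi$ is a $(gT)^{-C_0}$-solution on $[0,T]$ with $\phi(0)=\phi_g$, then
\[
\|\Pi(\phi(t))-\Pi(\phi^{CD}(t))\|_{\tr}\le Cg^{-c}\qquad\text{for }0\le t\le T~.
\]
\end{proposition}

Set
\[
\eps=R^{-2}~,\qquad\Lambda=\log(1/\eps)~,\qquad\Omega=\{\rho>0\}~,\qquad W=(U-\mu)_+~.
\]
The $\lambda_k$ are convex and increasing, and $\sum_k\dot\lambda_k^2/(2\omega_k^2)+1/D=1$. Hence $\dot\lambda_k\le C$ and $c\la t\ra\le\lambda_k\le C\la t\ra$. Convexity gives $\lambda_k\le1+t\dot\lambda_k$, so
\begin{equation}\label{rate}
\dot\lambda_k/\lambda_k\ge(t+C)^{-1}\qquad\text{for }t\ge1~.
\end{equation}
A direct computation using \eqref{ode} gives
\begin{equation}\label{conj}
S_t^{-1}(i\partial_t+\Delta)S_t=i\partial_t+\eps\sum_k\lambda_k^{-2}\partial_k^2-\frac{U-\mu}{\eps D}~.
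\end{equation}
Therefore $\psi=S_t^{-1}\phi$ satisfies
\begin{equation}\label{psi}
i\partial_t\psi=-\eps\sum_k\lambda_k^{-2}\partial_k^2\psi+\frac{U-\mu+|\psi|^2}{\eps D}\,\psi+e~,
\end{equation}
where $\int_0^T\|e\|_\Sigma\le CRT(gT)^{-C_0}$. Put $\sigma=|\psi|^2-\rho$ and $j=\im(\overline\psi\nabla\psi)$.

\begin{lemma}\label{energy}
On $[0,T]$ we have $|\|\psi\|_2-1|\le\eps$ and
\[
\|\nabla\psi\|_2^2\le C\Lambda~,\qquad\int\sigma^2+W|\psi|^2\le C\eps^2\Lambda\la t\ra~.
\]
\end{lemma}

\begin{proof}
The first claim follows from $|\frac d{dt}\|\psi\|_2|\le\|e\|_2$. Let
\[
\cE=\eps^2\sum_k\lambda_k^{-2}\|\partial_k\psi\|_2^2+\frac1D\int\frac12\sigma^2+W|\psi|^2~.
\]
At $t=0$, on the unit sphere, this is $\eps\cE_g(\phi)$ plus a constant. So $\psi(0)$ minimizes it. The normalized multiple of $\rho/\sqrt{\rho+\eps}$ shows that $\cE(0)\le C\eps^2\Lambda$. The energy identity for \eqref{psi} gives
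\[
\dot\cE\le-2\min_k\frac{\dot\lambda_k}{\lambda_k}\,\cE+C(1+\|\psi\|_\Sigma)^3\|e\|_\Sigma~.
\]
As long as $\cE\le1$, we have $\|\psi\|_\Sigma\le(gT)^C$. For large $C_0$ the last term then has integral at most $(gT)^{-10}$. By \eqref{rate} and continuity, $\cE\le C\eps^2\Lambda\la t\ra^{-2}$ on $[0,T]$.
\end{proof}

The factor $\Lambda$ comes from the edge of the cloud. Because of it, Lemma \ref{energy} determines $|\psi|$ but not the phase of $\psi$. We recover the phase by showing that the current is small in a weak sense. Let $\vartheta_n=\vartheta(n^2W)$.

\begin{lemma}\label{current}
If $Z_*$ is a polynomial vector field of degree less than $n$, then for $t\le T$
\[
\Big|\int\vartheta_nZ_*\cdot j(t)\Big|\le C(n\la t\ra)^C\eps\Lambda\,\|Z_*\|_{L^2(\Omega)}~.
\]
\end{lemma}

\begin{proof}
For a polynomial $Y$ of degree at most $n$, Markov's inequality on a convex body \cite{Wil} states that $\sup_\Omega|\nabla Y|\le Cn^2\sup_\Omega|Y|$. Thus $|Y|\ge\frac12\sup_\Omega|Y|$ on a ball of radius $cn^{-2}$ in $\Omega$. Taylor's formula and the same inequality control $Y$ within distance $Cn^{-2}$ of $\Omega$. Hence
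\begin{equation}\label{markov}
\|Y\|_{C^3(\operatorname{supp}\vartheta_n)}\le Cn^C\|\sqrt\rho\,Y\|_2~.
\end{equation}

For a real, smooth, compactly supported field $Z$, independent of time, the momentum identity for \eqref{psi} with $e=0$ reads
\begin{align}
\eps\frac d{dt}\int Z\cdot j={}&\eps^2\sum_{k,l}\lambda_k^{-2}\int2\partial_kZ_l\re(\partial_k\overline\psi\,\partial_l\psi)-\frac12\partial_k^2\partial_lZ_l\,|\psi|^2\notag\\
&+\frac1D\int\sigma\dv\big((\mu-U)Z\big)+\Big(\frac12\sigma^2+W|\psi|^2\Big)\dv Z~.\label{mom}
\end{align}
To obtain the second line, insert $|\psi|^2=\rho+\sigma$ in $\int\frac12|\psi|^4\dv Z-|\psi|^2Z\cdot\nabla U$. Now combine \eqref{mom} with the continuity equation and Lemma \ref{energy}. For time-dependent test functions we get
\begin{align}
\frac d{dt}\int Y\sigma+\eps Z\cdot j={}&\int\sigma\Big(\partial_tY+\frac1D\dv((\mu-U)Z)\Big)\notag\\
&+\eps\sum_k\int j_k\big(\partial_tZ_k+2\lambda_k^{-2}\partial_kY\big)+O(\eps^2\Lambda\|Z\|_{C^3})~.\label{weak}
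\end{align}
The forcing $e$ adds a term whose time integral is at most $\eps^2\sup_t\|(Y,Z)\|_{C^1}$.

We may take $Z_*$ real, with $\|Z_*\|_{L^2(\Omega)}=1$. The system
\[
\partial_sY+D^{-1}\dv((\mu-U)Z)=0~,\qquad\partial_sZ_k+2\lambda_k^{-2}\partial_kY=0
\]
is a linear ODE on the polynomials with $\deg Y\le n$ and $\deg Z<n$. Solve it with $(Y,Z)=(0,Z_*)$ at $s=t$. The quantity $\int_\Omega DY^2+\frac12\rho\sum_k\lambda_k^2Z_k^2$ changes only through its coefficients, so it is nondecreasing in $s$. By \eqref{markov}, the $C^3$ norm of $(Y,Z)$ on the support of $\vartheta_n$ is at most $Cn^C\la t\ra$ for $0\le s\le t$.

Use $(\vartheta_nY,\vartheta_nZ)$ in \eqref{weak}. The two integrands on the right then vanish unless $W\ge n^{-2}$. On that set Lemma \ref{energy} gives
\begin{equation}\label{outside}
\int_{W\ge n^{-2}}|\sigma|+\eps|j|\le Cn^2\eps^2\Lambda\la t\ra~.
\end{equation}
It remains to show that the initial term $\int\vartheta_nY(0)\sigma(0)$ is at most $C(n\la t\ra)^C\eps^2\Lambda$ in absolute value; recall that $j(0)=0$.

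The operator $Y'\mapsto\dv((\mu-U)\nabla Y')$ preserves the polynomials of degree at most $n$. It is symmetric in $L^2(\Omega)$, and its kernel consists of the constants. So $Y(0)$ is the sum of its mean over $\Omega$ and a term $\dv((\mu-U)\nabla Y')$. We have
\[
\int\rho|\nabla Y'|^2\le C\|Y(0)\|_{L^2(\Omega)}\sup_\Omega|\nabla Y'|~,
\]
so \eqref{markov} gives $\|\vartheta_n\nabla Y'\|_{C^3}\le Cn^C\la t\ra$. The mean is handled by $\int\sigma(0)=0$ and \eqref{outside}. For the other term, note that the right side of \eqref{mom} vanishes at $t=0$, by the Euler--Lagrange equation of $\psi(0)$. Take $Z=\vartheta_n\nabla Y'$ there, and use \eqref{outside} once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{CD}]
Let $n=\lceil\eps^{-c_1}\rceil$, with a small absolute $c_1>0$. First suppose that $t\le n$. On $\Omega$ put $w=\psi/\sqrt\rho$. From $\overline\psi\nabla\psi=\frac12\nabla|\psi|^2+ij$ we find
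\begin{equation}\label{gradw}
\rho^{3/2}\nabla w=i\psi j+\tfrac12\psi\nabla\sigma-\sigma\nabla\psi~.
\end{equation}
Test this with $\zeta\in C_0^1(\Omega;\C^3)$, where $\|\zeta\|_{C^1}\le1$. The last two terms contribute at most $C\|\sigma\|_2\|\psi\|_{H^1}\le C\eps\Lambda n^{1/2}$.

For the first term, mollify $\psi\zeta$ at scale $n^{-1/2}$. The $L^3$ error is at most $Cn^{-1/4}\Lambda^{1/2}$, and the mollified function has Lipschitz constant at most $Cn^{3/4}\Lambda^{1/2}$. By Jackson's theorem, a function on a fixed cube with Lipschitz constant $L$ is uniformly within $CL/n$ of a polynomial of degree less than $n$. So there is such a polynomial $Z_*$ with $\|\psi\zeta-\vartheta_nZ_*\|_3\le Cn^{-1/4}\Lambda^{1/2}$. Since $\|j\|_{3/2}\le C\Lambda$, Lemma \ref{current} and the choice of $c_1$ give
\begin{equation}\label{weakw}
\Big|\int\rho^{3/2}\zeta\cdot\nabla w\Big|\le C\Lambda^{3/2}(n^{-1/4}+n^C\eps)\le C\eps^{c_2}~.
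\end{equation}

Let $w_\delta$ be the mollification of $w$ at a small scale $\delta$, on the convex set $\Omega'=\{\rho\ge\delta^{1/2}\}$. By \eqref{weakw}, $|\nabla w_\delta|\le C\delta^{-C}\eps^{c_2}$ on $\Omega'$. The function $\rho$ varies by a bounded factor on balls of radius $\delta$ centered in $\Omega'$, and $\sqrt\rho\,\nabla w=\nabla\psi-\psi\nabla\rho/(2\rho)$. Therefore
\[
\|\sqrt\rho\,(w-w_\delta)\|_{L^2(\Omega')}\le C\delta(\Lambda^{1/2}+\delta^{-1/2})~.
\]
The mass of $\psi$ outside $\Omega'$ is at most $C(\delta+\|\sigma\|_2+\eps)$. Taking for $\delta$ a small power of $\eps$, we obtain $\|\psi-z\sqrt\rho\|_2\le C\eps^c$ for some $z\in\C$. Necessarily $|z|=1+O(\eps^c)$. This proves the claim for $t\le n$.

For $t\ge n$, let $\varphi$ be the normalized multiple of $(1-\vartheta(\eps^{-1/4}\rho))\sqrt\rho$. It is supported in $\Omega$, and
\begin{equation}\label{varphi}
\|\varphi-\sqrt\rho\|_2\le C\eps^{1/4},\quad\|\varphi\|_\infty\le C,\quad\|\nabla\varphi\|_2^2\le C\Lambda,\quad\|\varphi\|_{C^2}\le C/\eps~.
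\end{equation}
By \eqref{psi} and Lemma \ref{energy},
\[
\Big|\frac d{dt}\la\varphi,\psi\ra\Big|\le C\eps\Lambda t^{-2}+C\Lambda^{1/2}t^{-5/2}+\|e\|_2~.
\]
The integral of the right side over $[n,T]$ is $O(\eps^c)$. Hence $|\la\sqrt\rho,\psi(t)\ra|\ge1-C\eps^c$ on this interval as well.
\end{proof}

\section{The operator $b(f)$}\label{dress}

In this section we construct a field operator whose Heisenberg equation contains the scattering length in place of $v$. From now on $N$ is large.

Let $\F$ be the Bosonic Fock space over $L^2(\R^3)$, with annihilation operators $a_x$ and number operator $\mathcal N$. Put
\[
\alpha_x=N^{-1/2}a_x~,\qquad\tau=\big(1-N^{-1/2}|\mathcal N-N|\big)_+~.
\]
Let $\cH$ be the subspace where $|\mathcal N-N|\le\sqrt N+1$. Let $H$ act as $H_n$ in the $n$-particle sector, with the same $v$, and let $Q$ be its form. The form domain $\Q\subset\cH$ carries the norm
\[
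\|\Psi\|_\Q^2=\|\Psi\|^2+N^{-1}Q(\Psi)~.
\]
For $\Psi\in\cH$, we regard $x\mapsto\alpha_x\Psi$ and $x\mapsto u(x)\Psi$ as elements $\alpha\Psi$ and $u\Psi$ of $L^2(\R^3;\F)$. Note that $\|\alpha\Psi\|=(1+O(N^{-1/2}))\|\Psi\|$. On $L^2(\R^3;\F)$ define the form
\[
q(\Phi)=\int\|\nabla_x\Phi_x\|^2+\frac12\Big\la\Phi_x,\sum_jv(x-x_j)\Phi_x\Big\ra\,dx~.
\]
Then $Q(\Psi)=Nq(\alpha\Psi)$.

Let $\ell=N^{-3/4}$ and $\fa'=\fa/(1-\fa/\ell)\le2\fa$. We recall the following facts from \cite[Appendix C]{LSSY}. The minimum of $\int_{|x|<\ell}|\nabla\sfs|^2+\frac12v\sfs^2$ with boundary value $1$ is $4\pi\fa'$. The minimizer $\sfs$ is nonnegative, radial, nondecreasing and subharmonic in the ball. For $\ell/2\le|x|\le\ell$ it equals $(1-\fa/|x|)/(1-\fa/\ell)$. In particular $|\nabla\sfs|\le\fa'|x|^{-2}$. We extend $\sfs$ by $1$ outside the ball.

Let $\delta^r$ be the indicator function of $\{|x|\le r\}$, normalized in $L^1$. Define the multiplication operators
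\[
F_x=\min_j\sfs(x-x_j)~,\qquad\varrho_x^r=\frac1N\sum_j\delta^r(x-x_j)~,
\]
and the following bounded operators on $\cH$:
\begin{gather*}
b_0(f)=\int\overline{f(x)}\alpha_x\tau\,dx~,\qquad b(f)=\int\overline{f(x)}F_x\alpha_x\tau\,dx~,\\
K^r(f)=\int\overline{f(x)}\varrho_x^r\alpha_x\tau\,dx~.
\end{gather*}
For each configuration, $F_x=1$ outside a set of volume $CN\ell^3$. Hence
\begin{equation}\label{undress}
\|f(1-F)\chi\|\le CN^{-5/8}\|f\|_\infty\|\chi\|~,\qquad\|b(f)-b_0(f)\|\le CN^{-5/8}\|f\|_\infty~.
\end{equation}

The next lemma contains all the scattering theory that we need. It is proved in the Appendix.

\begin{lemma}\label{comm}
Let $f\in H^3$ and $\ell\le r\le1$, and put
\[
\varepsilon_r(f)=C(1+g)^2(r^{1/2}+N^{-1/8})\|f\|_{W^{1,\infty}}~.
\]
The operators $b(f)$ and $b(f)^*$ are bounded on $\Q$. For $\chi,\Psi\in\Q$,
\begin{gather}
\|b(f)\Psi\|_\Q\le C(\|f\|_2+\|f\|_\infty)\|\Psi\|_\Q~,\label{bQ}\\
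q(fF\chi)\le C(\|\nabla f\|_2^2+g\|f\|_\infty^2)\|\chi\|^2~.\label{qbound}
\end{gather}
If $q(\Phi)<\infty$, then
\begin{equation}\label{half}
\Big|q(fF\chi,\Phi)-\Big\la(-\Delta f)F\chi+\frac g2f\varrho^r\chi,\Phi\Big\ra\Big|\le\varepsilon_r(f)\|\chi\|_\Q\big(\|\Phi\|^2+q(\Phi)\big)^{1/2}.
\end{equation}
Finally, with $\la\chi,[b,H]\Psi\ra:=Q(b^*\chi,\Psi)-Q(\chi,b\Psi)$,
\begin{equation}\label{full}
\big|\big\la\chi,\big([b(f),H]-b(-\Delta f)-gK^r(f)\big)\Psi\big\ra\big|\le\varepsilon_r(f)\|\chi\|_\Q\|\Psi\|_\Q~.
\end{equation}
\end{lemma}

We add two elementary estimates. For a bounded $k$-particle operator $O$, let $\widehat O$ act in each sector as the average of $O$ over all $k$-tuples of distinct particles.

\begin{lemma}\label{ccr}
Let $\|f\|_2,\|f'\|_2,\|O\|\le1$ and $r\le1$. The commutator of $b_0(f')$ with any of $\tau$, $b_0(f)$, $K^r(f)$, $\widehat O$, or with their adjoints, has norm at most $Ckr^{-3}N^{-1/2}$.
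\end{lemma}

\begin{proof}
Changing $\mathcal N$ by one changes $\tau$ by at most $N^{-1/2}$. Each use of the canonical commutation relations gives a factor $1/N$, and $\|\delta^r\|_\infty\le Cr^{-3}$. For $\widehat O$, a given particle belongs to a fraction $k/n$ of the $k$-tuples in the $n$-particle sector.
\end{proof}

\begin{lemma}\label{replace}
Let $\chi\in\cH$ and $\|w\|_2,\|w'\|_2\le2$. Then
\begin{align*}
\big|\la f\varrho^r\chi,\Phi\ra-\|\chi\|^2\la f,|w|^2w'\ra\big|\le{}&Cr^{-3}\|f\|_2\|\chi\|\big(\|\Phi-w'\chi\|+\|(\alpha-w)\chi\|\big)\\
&+Cr^{1/2}\|f\|_\infty\|w\|_{H^1}^2\|\chi\|^2~.
\end{align*}
\end{lemma}

\begin{proof}
Replace $\Phi$ by $w'\chi$. In $\la\chi,\varrho_x^r\chi\ra=\int\delta^r(x-y)\|\alpha_y\chi\|^2dy$, replace $\alpha_y$ by $w(y)$. These two steps give the first error. The second comes from
\[
\|\delta^r*|w|^2-|w|^2\|_2\le Cr^{1/2}\||w|^2\|_{H^{1/2}}\le Cr^{1/2}\|w\|_{H^1}^2~.\qedhere
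\]
\end{proof}

\section{Decomposition into condensates}\label{decomp}

We now split a state into pieces, each of which is almost completely condensed. In sections \ref{decomp}--\ref{ground} we use the scales
\[
M_j=M^{p^j}\quad(1\le j\le5)~,\qquad g\le M~,\qquad N\ge M_5~.
\]
Here $p$ is a large absolute constant and $M$ is large. The exponents $C,c$ do not depend on $p$. Thus a product $M_j^CM_{j+1}^{-c}$ is bounded by $M_{j+1}^{-c/2}$, and we use this without comment.

Let $f_k$ be an orthonormal eigenbasis of $\sfh$, with nondecreasing eigenvalues $\nu_k$. Let $P$ be the projection onto the span $\fp$ of those $f_k$ with $\nu_k\le M_2$. The dimension $d$ of $\fp$ is at most $M_2^3$. We identify $\fp$ with $\R^{2d}$, using the product $\xi\cdot u=\re\la\xi,u\ra$ and the basis $\{e_l\}=\{f_k,if_k\}$. For $\xi\in\fp$ define the self-adjoint operators
\[
A(\xi)=\re b(\xi)~,\qquad B(\xi)=\im\big(b(-\Delta\xi)+gK^{1/M_4}(\xi)\big)~.
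\]
They are real-linear in $\xi$. We only use $\xi$ with all $|\xi_l|\le M_3$. For such $\xi$ we have $\|\xi\|_{H^4}\le M_3^C$ and $\|B(\xi)\|\le M_4^C$. By \eqref{full},
\begin{equation}\label{HA}
\big|\big\la\chi,\big(i[H,A(\xi)]-B(\xi)\big)\Psi\big\ra\big|\le M_4^{-1/3}\|\chi\|_\Q\|\Psi\|_\Q~.
\end{equation}
By Lemma \ref{ccr} and \eqref{undress},
\begin{equation}\label{almost}
\|[A(\xi),X]\|\le N^{-1/3}\qquad\text{for }X=\tau,\ A(\xi'),\ B(\xi'),\ \widehat O~,
\end{equation}
whenever $\|O\|\le M_2$ and $k\le M$.

Fix a real $G_0\in C_0^\infty((-1,1))$ with $\|G_0\|_2=1$, and let $G(\xi)=\prod_lM_3^{-1/2}G_0(\xi_l/M_3)$. For $u\in\fp$ define
\[
\Xi(u)=\Xi[\Psi](u)=(2\pi)^{-d}\int_\fp G(\xi)e^{-i\xi\cdot u}e^{iA(\xi)}\Psi\,d\xi~,\qquad m(u)=\|\Xi(u)\|^2~.
\]
By Plancherel's theorem, $\Psi\mapsto\Xi$ is an isometry from $\cH$ into $L^2(\fp;\cH)$. So $m$ is a probability density if $\|\Psi\|=1$. Since $\|[X,e^{iA}]\|\le\|[X,A]\|$, we also have
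\begin{equation}\label{pass}
\|X\Xi[\Psi]-\Xi[X\Psi]\|_{L^2}\le\sup_\xi\|[X,A(\xi)]\|\,\|\Psi\|~.
\end{equation}

Write $\hat u=u/\|u\|_2$. Let $\pi(u)$ be the point nearest to $u$, in $L^2$, of the closed convex set $\{w:\|w\|_2\le2,\ \|\nabla w\|_2\le M_1\}$. Put
\[
\tilde u=\vartheta(|x|/\sqrt{M_2})\,\pi(u)~.
\]
Then $\|\tilde u\|_2\le2$ and $\|\tilde u\|_{H^1}\le CM_1$ for every $u$.

\begin{proposition}\label{meter}
Let $\Psi\in\Q$ be a normalized $N$-particle state with $\tr\sfh\gamma\le M_1$. Then
\begin{gather}
\int\|\Xi\|_\Q^2\,du\le(1+N^{-1/2})\|\Psi\|_\Q^2~,\qquad\int\|u\|_\Sigma^2\,m\,du\le C\tr\sfh\gamma~,\label{m1}\\
\int\|(\alpha-u)\Xi\|^2+\|(1-\tau)\Xi\|^2+(\|u\|_2-1)^2m\ du\le CM_1/M_2~,\label{m2}\\
\Big\|\gamma^{(k)}-\int\Pi(\hat u)^{\otimes k}m\,du\Big\|_{\tr}\le M_2^{-1/3}\qquad(k\le M)~.\label{m3}
\end{gather}
If, in addition, $\Psi$ lies in the spectral subspace $H\le2NM_1$, then
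\begin{equation}\label{m4}
\int\|u-\tilde u\|_2^2\,m\,du\le CM_1/M_2~,\qquad\int\|\tilde u\|_\Sigma^2\,m\,du\le CM_1^2~.
\end{equation}
\end{proposition}

\begin{proof}
Since $A(\xi)$ is bounded on $\Q$, so is its exponential. By \eqref{HA}, the logarithmic derivative of $s\mapsto\|e^{isA}\Psi\|_\Q^2$ is at most $M_4^C/N$. Plancherel's theorem in $\Q$ gives the first part of \eqref{m1}.

Multiplication by $u_l$ corresponds to $-i\partial_{\xi_l}$. By Duhamel's formula and \eqref{almost},
\[
-i\partial_{\xi_l}e^{iA(\xi)}=A(e_l)e^{iA(\xi)}+O(N^{-1/3})~.
\]
Also $\|\partial_{\xi_l}G\|_2\le C/M_3$. Hence $\|(A(e_l)-u_l)\Xi\|_{L^2}\le C/M_3$. Taking $e_l=f_k$ and $e_l=if_k$, we get $\|(b(f_k)-\la f_k,u\ra)\Xi\|_{L^2}\le C/M_3$. Since $\tau\Psi=\Psi$, \eqref{pass} gives $\|(1-\tau)\Xi\|_{L^2}\le N^{-1/3}$. Using \eqref{undress} and summing over $k$, we obtain
\[
\int\|(P\alpha-u)\Xi\|^2du\le M_3^{-1}~.
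\]
Next apply \eqref{pass} to $\widehat O$ with $O=1-P$ and with $O=P\sfh$. This gives
\[
\int\|(1-P)\alpha\Xi\|^2du\le CM_1/M_2~,\qquad\int\|\sfh^{1/2}P\alpha\Xi\|^2du\le C\tr\sfh\gamma~.
\]
The rest of \eqref{m1} and \eqref{m2} follows, since $\|\alpha\Xi\|=(1+O(N^{-1/2}))\|\Xi\|$.

For $O=1-\Pi(\hat u)$ we have $\la\Xi(u),\widehat O\Xi(u)\ra\le2\|(\alpha-u)\Xi(u)\|^2$. Consequently, for any $k$-particle operator $O$ of norm one,
\[
\big|\la\Xi,\widehat O\Xi\ra-m\tr\big(O\,\Pi(\hat u)^{\otimes k}\big)\big|\le C\sqrt k\,\|\Xi\|\,\|(\alpha-u)\Xi\|~.
\]
Integrating in $u$ and using \eqref{pass}, we obtain \eqref{m3}.

For \eqref{m4}, work in the closure of $\Q$, which is invariant under $A(\xi)$. Let $\Theta=\vartheta(H/2NM_1)$. By \eqref{HA}, $\|[(1+H/N)^{-1},A(\xi)]\|\le M_4^C/N$. The operator $\Theta$ is a smooth function of this resolvent, with $C^3$ norm at most $M_1^C$. By Fourier inversion, $\|[\Theta,A(\xi)]\|\le N^{-1/3}$. Since $\Theta\Psi=\Psi$, we get $\|(1-\Theta)\Xi\|_{L^2}\le N^{-1/3}$.

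Where $m>0$, the function $w(x)=\la\Theta\Xi,\alpha_x\Theta\Xi\ra/m$ satisfies $\|w\|_2\le2$ and $\|\nabla w\|_2\le2\sqrt{M_1}$. Therefore
\[
\|u-\pi(u)\|_2\|\Xi\|\le\|u-w\|_2\|\Xi\|\le\|(\alpha-u)\Xi\|+4\|(1-\Theta)\Xi\|~.
\]
Finally, use \eqref{m1}, \eqref{m2} and the inequalities
\begin{gather*}
\|u-\tilde u\|_2\le\|u-\pi(u)\|_2+M_2^{-1/2}\|xu\|_2~,\\
\|x\tilde u\|_2\le\|xu\|_2+2M_2^{1/2}\|u-\pi(u)\|_2~.\qedhere
\end{gather*}
\end{proof}

\section{The superposition theorem}\label{paths}

In this section we prove Theorem \ref{super} with $p_0=p^5$. We show that $m$ solves a continuity equation, follow its characteristics, and then regularize them.

Let $\Psi$ be as in the theorem, and let $\Psi'$ be the normalized multiple of $\vartheta(H/NM_1)\Psi$. Then $\|\Psi-\Psi'\|\le C(M/M_1)^{1/2}$. The continuity equation for $|e^{-itH}\Psi|^2$ gives
\[
\|x_1e^{-itH}\Psi\|\le(1+2|t|)\sqrt M\qquad(t\in\R)~.
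\]
Writing $\vartheta$ as a Fourier integral, we see that $\Psi_t=e^{-itH}\Psi'$ satisfies all the hypotheses of Proposition \ref{meter} for $0\le t\le M$. Let $\Xi(t,u)$ and $m(t,u)$ be associated with $\Psi_t$. As a $\Q$-valued function, $\Xi$ is smooth in $t$ and of Schwartz class in $u$. Define $J(t,u)\in\fp$ by
\[
\xi\cdot J=\la\Xi,B(\xi)\Xi\ra~.
\]

\begin{proposition}\label{cont}
For $0\le t\le M$,
\begin{gather}
\int|\partial_tm+\dv_uJ|\,du\le M_4^{-c}~,\label{c1}\\
\int\big\|\sfh^{-6}\big(iJ+m(\Delta u-g|\tilde u|^2\tilde u)\big)\big\|_2\,du\le M_2^{-c}~.\label{c2}
\end{gather}
\end{proposition}

\begin{proof}
In the sense of forms on $\Q$,
\[
[H,e^{iA(\xi)}]=\int_0^1e^{i(1-s)A(\xi)}\,i[H,A(\xi)]\,e^{isA(\xi)}ds~.
\]
By \eqref{HA} and \eqref{almost}, this equals $B(\xi)e^{iA(\xi)}$ up to a map from $\Q$ to its dual $\Q^*$ of norm at most $CM_4^{-1/3}$. After the Fourier transform in $\xi$, we obtain
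\[
\partial_t\Xi=-iH\Xi-\sum_lB(e_l)\partial_{u_l}\Xi+\mathcal R~,\qquad\|\mathcal R\|_{L^2(\fp;\Q^*)}\le M_4^{-c}~.
\]
Pair this with $\Xi$ and take twice the real part. The term with $H$ drops out, and \eqref{c1} follows from \eqref{m1}.

Now let $k\le d$ and $r=M_2^{-1/12}$. We have
\[
\la f_k,iJ\ra=\big\la\Xi,\big(b(-\Delta f_k)+gK^{1/M_4}(f_k)\big)\Xi\big\ra~.
\]
Applying \eqref{full} twice, we may replace $K^{1/M_4}$ by $K^r$ at the cost of $2\varepsilon_r(f_k)\|\Xi\|_\Q^2$. To the term with $K^r$ we apply Lemma \ref{replace}, with $\Phi=\alpha\tau\Xi$ and $w=w'=\tilde u$. In the linear term we use \eqref{undress} and replace $\alpha\tau$ by $u$. Since $\|f_k\|_{H^4}\le C\nu_k^2$, Proposition \ref{meter} yields
\[
\int\big|\big\la f_k,iJ+m(\Delta u-g|\tilde u|^2\tilde u)\big\ra\big|\,du\le M_1^C\big(r^{1/2}+r^{-3}M_2^{-1/2}\big)\nu_k^2\le M_2^{-c}\nu_k^2~.
\]
For $k>d$ the left side is at most $M_1^C\nu_k$, which is also bounded by $M_2^{-c}\nu_k^2$. Since $\sum_k\nu_k^{-4}<\infty$, this proves \eqref{c2}.
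\end{proof}

We use the following regularization lemma, which concerns \eqref{GP} only. All time norms are over $[0,M]$. Put
\[
\mathcal Tw(t)=e^{it\Delta}\phi_0-ig\int_0^te^{i(t-s)\Delta}|w|^2w\,ds~,\qquad\|w\|_{\mathcal S}=\|w\|_{L^\infty L^2}+\|w\|_{L^2L^6}~.
\]

\begin{lemma}\label{picard}
Suppose $\|w\|_{L^\infty H^1}+\|w\|_{L^2\Sigma}\le M_1^C$, and let $\phi_j=\mathcal T^jw$ for $j=1,2,3$. Then $\phi_j\in C([0,M];\Sigma)$ and
\begin{equation}\label{str}
\|\phi_j\|_{\mathcal S}+\|\nabla\phi_j\|_{\mathcal S}+\|x\phi_j\|_{\mathcal S}\le M_1^C~.
\end{equation}
If also $\|w-\phi_1\|_{L^2L^2}\le M_2^{-c}$, then $\|\phi_3-\phi_1\|_{\mathcal S}\le M_2^{-c}$, and $\phi_3$ is an $M_2^{-c}$-solution.
\end{lemma}

\begin{proof}
The endpoint Strichartz estimate \cite{KT} states that
\[
\|\phi\|_{\mathcal S}\le C\|\phi(0)\|_2+C\|(i\partial_t+\Delta)\phi\|_{L^2L^{6/5}}~.
\]
Each of the operators $Z=1,\ \nabla,\ x+2it\nabla$ commutes with $i\partial_t+\Delta$, and
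\[
\|Z(|w|^2w)\|_{L^2L^{6/5}}\le C\|w\|_{L^\infty H^1}^2\|Zw\|_{L^2L^2}~.
\]
This proves \eqref{str} and the continuity. In the same way, $\mathcal T$ is Lipschitz from $L^2L^2$ to $\mathcal S$, with constant $M_1^C$, on the functions at hand. Under the additional hypothesis, $\phi_1-\phi_2$ and $z=\phi_2-\phi_3$ therefore have $\mathcal S$ norm at most $M_2^{-c}$.

The forcing for $\phi_3$ is $e=g(|\phi_2|^2\phi_2-|\phi_3|^2\phi_3)$. With $\beta=|\phi_2|+|\phi_3|$,
\[
|xe|+|\nabla e|\le Cg\,\beta\,(|x|\beta+|\nabla\phi_2|)\,|z|+Cg\,\beta^2|\nabla z|~.
\]
The first term has $L^1L^2$ norm at most $M_1^C\|z\|_{L^2L^6}$.

For the second term let $L\ge1$. By \eqref{str} and Sobolev's inequality, $\|\phi_j\|_{L^2L^\infty}\le M_1^C$. On the set where $\beta>L$ or $|x|>L$, the function $\beta^2$ is at most $L^{-1}(\beta+|x|)\beta^2$. So it has $L^2L^3$ norm at most $M_1^C/L$ there, and this set contributes at most $M_1^C/L$.

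On the remaining set we use the local smoothing estimate \cite{CS},
\[
\||\nabla|^{1/2}e^{it\Delta}f\|_{L^2(\R\times\{|x|\le L\})}\le CL^{1/2}\|f\|_2~.
\]
We have $z(0)=0$ and $\|(i\partial_t+\Delta)z\|_{L^1H^1}\le M_1^C$. Splitting $z$ at frequency $L^7$, we find
\[
\|\nabla z\|_{L^2([0,M]\times\{|x|\le L\})}\le M_1^C\big(L^{-3}+L^7\|z\|_{\mathcal S}\big)~.
\]
Altogether, $\|e\|_{L^1\Sigma}\le M_1^C(L^{-1}+L^9\|z\|_{\mathcal S})$. Take for $L$ a small power of $M_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{super}]
Let $\overline m$ be the sum of $m$ and $e^{-N}$ times the standard Gaussian density on $\fp$. The vector field $J/\overline m$ is smooth and bounded. Let $u(t)=u(t;u_0)$ be its flow, and put
\[
m_*(u_0)=\inf_{0\le t\le M}\ \overline m(t,u(t))\det\frac{\partial u(t)}{\partial u_0}~.
\]
The time derivative of the expression under the infimum is $\partial_tm+\dv_uJ$ times the determinant. So \eqref{c1} gives $\int m_*\ge1-M_4^{-c}$. By construction, the image of $m_*du_0$ under $u_0\mapsto u(t)$ is bounded by $\overline m(t,u)du$.

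Consequently the bounds of Propositions \ref{meter} and \ref{cont} apply to integrals over paths with respect to $m_*$; the Gaussian part is negligible. By \eqref{m4}, \eqref{c2} and Chebyshev's inequality, outside a set of measure $M_1^{-c}$ we have
\begin{equation}\label{good}
\int_0^M\|\tilde u\|_\Sigma^2\,dt\le M_1^4~,\qquad\int_0^M\big\|\sfh^{-6}\big(i\dot u+\Delta u-g|\tilde u|^2\tilde u\big)\big\|_2\,dt\le M_2^{-c}~.
\end{equation}

Next apply \eqref{m2} and \eqref{m3} to the original state $\Psi$. Since $\la\phi_0,\gamma(0)\phi_0\ra\ge1-M_5^{-1}$, its density gives probability at least $1-M_2^{-c}$ to the event
\begin{equation}\label{init}
\inf_\theta\|u_0-e^{i\theta}\phi_0\|_2\le M_2^{-c}~.
\end{equation}
The densities of $\Psi$ and $\Psi'$ differ by at most $2\|\Psi-\Psi'\|$ in $L^1$. So the set $E_1$ of paths satisfying \eqref{good} and \eqref{init} has measure at least $1-M_1^{-c}$.

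On $E_1$, multiply both $u$ and $\tilde u$ by the constant phase that makes $\la\phi_0,u_0\ra$ positive. Let $\phi_j=\mathcal T^j\tilde u$. Duhamel's formula and the bound $\|\sfh^{-6}e^{it\Delta}\sfh^6\|\le C\la t\ra^{12}$ give
\[
\sup_{t\le M}\|\sfh^{-6}(u(t)-\phi_1(t))\|_2\le M_2^{-c}~.
\]
We combine this with \eqref{m4}, \eqref{str} and the interpolation inequality $\|z\|_2\le\|\sfh^{-6}z\|_2^{1/13}\|z\|_\Sigma^{12/13}$. For each $t\le M$ we get
\begin{equation}\label{close}
\int_{E_1}\big(\|\tilde u(t)-\phi_1(t)\|_2^2+\|u(t)-\phi_1(t)\|_2^2\big)\,m_*\,du_0\le M_2^{-c}~.
\end{equation}
Integrate in $t$ and use Chebyshev's inequality. The second hypothesis of Lemma \ref{picard} then holds on a set $E_2\subset E_1$ of measure at least $1-M_1^{-c}$.

The required probability measure is the law of $\phi_3$ under the normalized restriction of $m_*$ to $E_2$. Each $\phi_3$ is an $M_2^{-c}$-solution with initial value $\phi_0$, so $\|\phi_3(t)\|_2=1+O(M_2^{-c})$. By \eqref{close} and Lemma \ref{picard}, $\E\|u(t)-\phi_3(t)\|_2\le M_2^{-c}$. Before the change of phase, which does not affect $\Pi(\hat u)$, the law of $u(t)$ is within $M_1^{-c}$ of $m(t,u)du$ in total variation. Hence \eqref{m3} and $\|\Psi-\Psi'\|\le M_1^{-c}$ give
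\[
\|\gamma^{(k)}(t)-\E\,\Pi(\phi_3(t))^{\otimes k}\|_{\tr}\le M_1^{-c}\le M^{-1}~.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
Let $\mathcal X=L^\infty H^1\cap L^2W^{1,6}$ on an interval $[0,t]\subset[0,T]$. Conservation of energy and the Strichartz estimate give $\|\phi\|_{\mathcal X}\le M^C$. A product of three functions in $\mathcal X$ lies in $L^1H^1$.

Let $\phi+w$ be an $\eta$-solution with $w(0)=0$. Duhamel's formula for the linearized equation bounds $w$ in $L^\infty H^1$, and the Strichartz estimate then bounds it in $\mathcal X$. The result is
\[
\|w\|_{\mathcal X}\le M^C(\eta+\|w\|_{\mathcal X}^2+\|w\|_{\mathcal X}^3)~.
\]
By continuity in $t$, $\|w\|_{\mathcal X}\le M^{-2}$ if $\eta=M^{-C'}$ with $C'$ large. Now apply Theorem \ref{super} with $M^{C'}$ in place of $M$.
\end{proof}

\section{Estimates for the initial state}\label{ground}

Theorem \ref{super} requires a version of the theorem of Lieb and Seiringer \cite{LS} with polynomial dependence on $g$. We derive it from the preceding estimates.

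Let $e_g=\cE_g(\phi_g)\le CM$. The function $\phi_g$ is the ground state of $L_g=-\Delta+U+g\phi_g^2$, with eigenvalue $e_g+\frac g2\int\phi_g^4\le2e_g$. The eigenvalue equation gives $\|\phi_g\|_{H^2}\le M^C$.

\begin{lemma}\label{gap}
The spectral gap $\Gamma$ of $L_g$ is at least $M^{-C}$.
\end{lemma}

\begin{proof}
Assume $\Gamma\le1$, and let $w\phi_g$ be a normalized second eigenfunction. Then $\Gamma=\int\phi_g^2|\nabla w|^2$. Both $\phi_g$ and $w\phi_g$ have mass at most $C/M$ outside $\{|x|\le M\}$. Since they are orthogonal,
\begin{equation}\label{orth}
\int_{|x|\le M}\phi_g^2|w-z|^2\ge\frac12\qquad\text{for all }z\in\C~.
\end{equation}
By Steiner symmetrization and uniqueness, $\phi_g$ is symmetric decreasing in each coordinate. So it decreases along rays, and $\phi_g(0)\ge cM^{-3/2}$. Since $H^2\subset C^{1/2}$, we have $\phi_g\ge\phi_g(0)/2$ on a ball $\{|x|\le\theta M\}$ with $\theta=M^{-C}$.

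Integration along rays gives
\[
\int_{|x|\le M}\phi_g^2|w(x)-w(\theta x)|^2\le M^2\theta^{-3}\Gamma~.
\]
Let $z$ be the mean of $w$ on the small ball. Poincar\'e's inequality on that ball gives $\int_{|x|\le M}\phi_g^2|w(\theta x)-z|^2\le M^C\Gamma$. Now compare with \eqref{orth}.
\end{proof}

\begin{proposition}\label{BEC}
Let $M$ be large, $g\le M$ and $N\ge M_5$. A normalized ground state $\Psi$ of $H_N+\sum_jU(x_j)$ has energy at most $N(e_g+1)$, and $\la\phi_g,\gamma(0)\phi_g\ra\ge1-M^{-1}$.
\end{proposition}

\begin{proof}
For an upper bound take the trial function $\mathcal D\,\phi_g^{\otimes N}$, where $\mathcal D=\min_{i<j}\sfs(x_i-x_j)$. Its squared norm is at least $1-CN^2\ell^3\|\phi_g\|_\infty^2$. Also
\[
\sum_j|\nabla_j\mathcal D|^2+\sum_{i<j}v(x_i-x_j)\mathcal D^2\le\sum_{i<j}(2|\nabla\sfs|^2+v\sfs^2)(x_i-x_j)~.
\]
By Young's inequality, these terms contribute at most $4\pi\fa'N^2\int\phi_g^4$ to the energy. The terms with one derivative on $\mathcal D$ contribute at most $M^CN^2\|\nabla\sfs\|_1\le M^CN\ell$. Therefore
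\begin{equation}\label{upper}
N^{-1}Q(\Psi)+\tr U\gamma\le e_g+M^CN^{-1/4}~.
\end{equation}

In particular $\tr\sfh\gamma\le CM$, and Proposition \ref{meter} applies to $\Psi$. Let
\[
\mathcal G=\{u\in\fp:\ \|u\|_\Sigma\le M^{C_1},\ |\|u\|_2-1|\le M_1^{-1}\}~,
\]
where $C_1$ is a large absolute constant, fixed before $p$. The complement of $\mathcal G$ has probability at most $CM^{1-2C_1}$. For $u\in\mathcal G$, let $f$ be the part of $u$ with frequencies at most $M_1^2$, and let $w=\vartheta(|x|/M_1)f$. Since $q\ge0$,
\[
N^{-1}Q(\Xi)=q(\alpha\Xi)\ge2\re q(fF\Xi,\alpha\Xi)-q(fF\Xi)~.
\]
Evaluate both terms by \eqref{half} and Lemma \ref{replace}, with $r=M_2^{-1/12}$. In doing so, replace $\alpha\Xi$ by $u\Xi$ using \eqref{m2}, and replace $F$ by $1$ using \eqref{undress}. The errors have total integral at most $M_2^{-c}$ over $\mathcal G$. The main term is $m$ times
\begin{multline*}
2\re\Big\la f,\Big(-\Delta+\frac g2|u|^2\Big)u\Big\ra-\Big\la f,\Big(-\Delta+\frac g2|u|^2\Big)f\Big\ra\\
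=\|\nabla f\|_2^2+\frac g2\int|u|^2\big(|u|^2-|u-f|^2\big)~.
\end{multline*}
For the trap, apply \eqref{m3} to the bounded function $U\vartheta(|x|/M_1)^2\le U$.

On $\mathcal G$ we have $\|u-f\|_2\le M^{C_1}M_1^{-2}$ and $\|\nabla w\|_2\le\|\nabla f\|_2+C/M_1$. Both $u-f$ and $u-w$ have norm at most $M_1^{-c}$ in $L^2\cap L^4$. With \eqref{m1} and \eqref{upper}, we conclude that
\[
\int_{\mathcal G}\cE_g(w)\,m\,du\le e_g+M_1^{-c}~.
\]
On the other hand, Lemma \ref{gap} gives
\[
\cE_g(w)\ge\la w,L_gw\ra-\frac g2\int\phi_g^4\ge e_g+M^{-C}\big(1-|\la\phi_g,\hat u\ra|^2\big)-M_1^{-c}~.
\]
Hence $\int(1-|\la\phi_g,\hat u\ra|^2)\,m\,du\le M^{C-2C_1}+M_1^{-c}$, where $C$ does not depend on $C_1$. Choose $C_1$ large and use \eqref{m3}.
\end{proof}

\section{Estimates for large times}\label{late}

Theorem \ref{super} covers times up to a power of $N$. Beyond that we use a version of Cook's argument, which needs decay of a test function only.

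\begin{lemma}\label{cook}
Let $\Psi\in\Q$ be a normalized $N$-particle state. Let $f\in C^1([T,\infty);H^3)$, with $\|f(t)\|_2=1$ and $\|f(t)\|_\infty\le1$. Then the oscillation of $\la f(t),\gamma(t)f(t)\ra$ on $[T,\infty)$ is at most
\[
CN^{-5/8}+C(1+g)^2\|\Psi\|_\Q^2\int_T^\infty\|(i\partial_t+\Delta)f\|_2+\|f\|_{W^{1,\infty}}\ dt~.
\]
\end{lemma}

\begin{proof}
Let $\Psi_t=e^{-itH}\Psi$. By \eqref{undress}, $\la f,\gamma f\ra=\|b(f)\Psi_t\|^2+O(N^{-5/8})$. Moreover,
\[
\frac d{dt}\|b(f)\Psi_t\|^2=2\re\big\la b(f)\Psi_t,\big(b(\partial_tf)-i[b(f),H]\big)\Psi_t\big\ra~.
\]
Apply \eqref{full} with $r=1$, together with \eqref{bQ}. The linear terms combine to $b(\partial_tf-i\Delta f)$. For the cubic term use $\|K^1(f)\|\le C\|f\|_\infty$, which holds because $x\mapsto\varrho_x^1$ is bounded in $L^2$, uniformly over configurations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) We may assume that $g$ is large. Let $f(t)=S_t\varphi$, with $\varphi$ as in \eqref{varphi}. Then $\|f-\phi^{CD}\|_2\le Cg^{-c}$ for all $t$. By \eqref{conj} and the definition of $S_t$,
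\[
\|(i\partial_t+\Delta)f\|_2+\|f\|_{W^{1,\infty}}\le g^Ct^{-3/2}\qquad(t\ge1)~.
\]
Choose $T=g^{C_2}$, with $C_2$ absolute, so that the integral of the right side over $[T,\infty)$ is at most $g^{-4}$. Let $M=(gT)^{C_0}$.

If $\kappa$ is small, the condition $N\ge g^{1/\kappa}$ allows us to apply Proposition \ref{BEC} with $M^{p_0}$ in place of $M$. This verifies the hypotheses of Theorem \ref{super} with $\phi_0=\phi_g$. It also shows that $\|\Psi\|_\Q^2\le Cg$.

Proposition \ref{CD} applies to every path given by Theorem \ref{super}. This proves the claim on $[0,T]$. By Lemma \ref{cook}, $\la f(t),\gamma(t)f(t)\ra\ge1-Cg^{-c}$ for all $t\ge T$. The claim for $t\ge T$ follows from
\[
\|\gamma-\Pi(f)\|_{\tr}\le2(1-\la f,\gamma f\ra)^{1/2}~.
\]

(2) It suffices to consider a sequence $N\to\infty$ along which $g\to g_*\in[0,\infty]$. If $g_*=\infty$, use part (1) and apply Proposition \ref{CD} to the exact solution $\phi^{GP}$.

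Suppose $g_*<\infty$. On any fixed interval $[0,T]$, the solutions $\phi^{GP}$ are bounded in $L^2W^{1,6}$. So their linearized propagators are uniformly bounded on $H^1$. Proposition \ref{BEC} and Corollary \ref{linear}, with $M$ a small power of $N$, give the convergence on $[0,T]$.

By uniqueness of the minimizer, $\phi_g\to\phi_{g_*}$ in $L^2$. Hence $\phi^{GP}(T)$ converges in $L^2$ to $\phi_*(T)$, where $\phi_*$ is the solution with coupling $g_*$. By \cite{GV}, $e^{-it\Delta}\phi_*(t)$ converges in $L^2$ as $t\to\infty$. Given $\eta>0$, we can therefore choose a normalized free wave $f$ with Schwartz data, and then a large $T$, such that
\[
\|\phi_*(T)-f(T)\|_2+\int_T^\infty\|f\|_{W^{1,\infty}}\,dt\le\eta~.
\]
Lemma \ref{cook} gives $\la f,\gamma f\ra\ge1-C\eta-o(1)$ for all $t\ge T$, with $C$ depending on $g_*$. The same bound holds for $|\la f,\phi^{GP}\ra|$, because
\[
\Big|\frac d{dt}\la f,\phi^{GP}\ra\Big|\le g\|f\|_\infty\|\phi^{GP}\|_3^3~.
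\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\appendix

\section{Computation of the commutator}

Here we prove Lemma \ref{comm}. It is enough to work in one sector, and then to sum by the Cauchy--Schwarz inequality. So let $N/2\le n\le2N$ and $X=(x_1,\dots,x_n)$. Let $\chi=\chi(X)$ be symmetric, and let $\Phi=\Phi(x,X)$.

Write $\sfs_j$, $v_j$, $\delta_j^r$ for these functions evaluated at $x-x_j$. Let $\sigma_j$ be the uniform probability measure on the sphere $|x-x_j|=\ell$. The minimum defining $F$ is attained at the particle nearest to $x$. Hence $\sum_j|\nabla_jF|^2=|\nabla_xF|^2$ almost everywhere, and
\begin{equation}\label{cap}
|\nabla_xF|^2+\frac12\sum_jv_jF^2\le\sum_j\Big(|\nabla\sfs_j|^2+\frac12v_j\sfs_j^2\Big)~.
\end{equation}
Each term on the right has integral $4\pi\fa'$ in $x$. With the product rule, this gives \eqref{bQ}, \eqref{qbound} and the boundedness of $b(f)^*$ on $\Q$.

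For \eqref{half} and \eqref{full} we may assume that $\chi$ and $\Phi$ are bounded, by truncation. We normalize
\[
\|f\|_{W^{1,\infty}}=\|\chi\|_\Q=\|\Phi\|^2+q(\Phi)=1~,
\]
and call a term {\em negligible} if it is bounded by $C(1+g)^2(r^{1/2}+N^{-1/8})$.

{\bf Preliminary bounds.}
Let $\cJ=\cJ(X)$ be the set of indices $j$ such that $|x_j-x_k|\le2\ell$ for some $k\ne j$. Hardy's inequality and the symmetry of $\chi$ give
\begin{equation}\label{hardy}
\int\frac{|\chi|^2}{|x_j-x_k|^2}\le C~,\qquad\int1_{j\in\cJ}|\chi|^2\le CN\ell^2=CN^{-1/2}~.
\end{equation}
It follows that
\begin{equation}\label{crowd}
\int|\chi|^2\sum_{j\in\cJ}\Big(|\nabla\sfs_j|^2+\frac12v_j\sfs_j^2\Big)\,dx\,dX\le CgN^{-1/2}~.
\end{equation}
Next, $\|\nabla\sfs\|_{6/5}\le C\fa\ell^{1/2}$. So Sobolev's inequality in $x$ gives
\begin{equation}\label{first}
\sum_j\int|\nabla\sfs_j|\,(|\chi|+|\nabla_j\chi|)\,|\Phi|\,dx\,dX\le Cg\ell^{1/2}~.
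\end{equation}

{\bf The main term.}
Define
\[
\mathcal M=4\pi\fa'\sum_j\int\overline\chi\int\overline f\,\Phi\,d\sigma_j(x)\,dX~.
\]
Let $\nu$ be a measure on $\R^3$ depending on $X$, with Coulomb energy $I(\nu)=\iint|x-y|^{-1}d\nu\,d\nu$. By the duality of $\dot H^1$ and $\dot H^{-1}$,
\[
\Big|\int\overline\chi\int\overline f\,\Phi\,d\nu\,dX\Big|^2\le C\int|\chi|^2I(\nu)\,dX~.
\]
For $\nu\ge0$ the same bound holds with absolute values inside the integrals.

By Newton's theorem, the mutual energy of $\sigma_j$ or $\delta_j^r$ with $\sigma_k$ or $\delta_k^r$ is at most $C/\max(|x_j-x_k|,\ell)$. The mutual energy of $\sigma_j-\delta_j^r$ and $\sigma_k-\delta_k^r$ vanishes if $|x_j-x_k|\ge2r$. Using \eqref{hardy}, we obtain
\begin{align*}
\int|\chi|^2I\Big(\fa\sum_j(\sigma_j-\delta_j^r)\Big)&\le C\fa^2(N/\ell+N^2r)\le Cg^2(N^{-1/4}+r)~,\\
\int|\chi|^2I\Big((\fa'-\fa)\sum_j\sigma_j\Big)&\le C\fa^4\ell^{-2}N^2\le Cg^4N^{-1/2}~,\\
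\int|\chi|^2I\Big(\fa\sum_{j\in\cJ}\sigma_j\Big)&\le C\fa^2(N^{1/2}/\ell+N^{7/4})\le Cg^2N^{-1/4}~.
\end{align*}
The first two lines show that $\mathcal M=\frac g2\la f\varrho^r\chi,\Phi\ra$ up to a negligible term. The third shows that $\mathcal M$ changes by a negligible amount if we remove from its $j$-th integral any region on which $j\in\cJ$.

{\bf Proof of \eqref{half}.}
The Euler--Lagrange equation of $\sfs$ is
\begin{equation}\label{EL}
\int\nabla\sfs_j\cdot\nabla\zeta+\frac12v_j\sfs_j\zeta\ dx=4\pi\fa'\int\zeta\,d\sigma_j~,
\end{equation}
for all $\zeta\in H^1$ with $\int v_j|\zeta|^2<\infty$. An integration by parts gives
\begin{align*}
q(fF\chi,\Phi)={}&\la(-\Delta f)F\chi,\Phi\ra-\int\overline\chi\,\Phi\,\nabla_xF\cdot\nabla\overline f\\
&+\int\overline{f\chi}\Big(\nabla_xF\cdot\nabla_x\Phi+\frac12\sum_jv_jF\Phi\Big)~.
\end{align*}
The second term is negligible by \eqref{first}.

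The last integrand is supported in the union of the balls $|x-x_j|\le\ell$. The balls with $j\in\cJ$ give a negligible contribution, by the Cauchy--Schwarz inequality, \eqref{cap} and \eqref{crowd}. A ball with $j\notin\cJ$ meets no other ball, so $F=\sfs_j$ on it. There we apply \eqref{EL} with $\zeta=\overline f\Phi$. This produces the $j$-th term of $\mathcal M$, and a term with $\nabla f$ which is covered by \eqref{first}. This proves \eqref{half}.

{\bf Proof of \eqref{full}.}
Now let $\Phi$ be the $(n+1)$-particle component of $\Psi$. It is symmetric in all variables, and $q(\Phi)=Q(\Phi)/(n+1)$. We omit the bounded factor $\tau\sqrt{(n+1)/N}$, which is common to all three terms in \eqref{full}. In $Q(b^*\chi,\Psi)-Q(\chi,b\Psi)$ the potentials $v(x_j-x_k)$ cancel. What remains is
\[
q(fF\chi,\Phi)+\sum_j\int\overline{f\chi}\Big(\nabla_jF\cdot\nabla_j\Phi+\frac12v_jF\Phi\Big)-\sum_j\int\overline f\,\Phi\,\nabla_jF\cdot\nabla_j\overline\chi~.
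\]
The first term is given by \eqref{half}, and the last is negligible by \eqref{first}. We claim that the middle sum is another copy of $\mathcal M$, up to negligible terms.

Let $\mathcal O_j$ be the set where $|x-x_k|>\ell$ for all $k\ne j$. This condition does not involve $x_j$, and $F=\sfs_j$ on $\mathcal O_j$. So on $\mathcal O_j$ we may apply \eqref{EL} in the variable $x_j$, with $\zeta=\overline\chi\Phi$. We obtain the $j$-th term of $\mathcal M$ restricted to $\mathcal O_j$, and a term covered by \eqref{first}.

Outside $\mathcal O_j$, the condition $|x-x_j|\le\ell$ forces $j\in\cJ$. Thus the missing part of $\mathcal M$ is negligible. So is the part of the middle sum which lies outside $\mathcal O_j$ and contains $v_j$, by \eqref{crowd} and $q(\Phi)\le1$.

It remains to treat the gradient part outside $\mathcal O_j$. Recall that $\nabla_jF=0$ unless $x_j$ is the nearest neighbor of $x$. Exchanging $x$ and $x_j$, we find
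\begin{multline*}
\sum_j\int1_{\{x_j\text{ is the nearest neighbor of }x\}}|\nabla_j\Phi|^2\\
=\int\#\{j:\ x\text{ is the nearest neighbor of }x_j\}\,|\nabla_x\Phi|^2\le C~.
\end{multline*}
Indeed, any two such points $x_j$ subtend an angle of at least $\pi/3$ at $x$, so their number is bounded. By the Cauchy--Schwarz inequality and \eqref{crowd}, this last part is negligible as well. The two copies of $\mathcal M$ add up to $g\la f\varrho^r\chi,\Phi\ra$, which proves \eqref{full}.

\end{document}
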